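\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[vmargin=25mm,hmargin=22mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Anti-self-dual blowups without neck-stretching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shevchishin and Smirnov proved that, on a closed oriented four-manifold with $b_2^+\le 3$, the classes dual to disjoint embedded $(-1)$-spheres are simultaneously anti-self-dual for some Riemannian metric. We give a short proof whose only analytic input is the Hodge theorem, and which needs no assumption on $b_2^+$. The same argument shows that the period map of every closed, connected, oriented four-manifold is surjective.
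\end{abstract}

\maketitle

\section{Main result}\label{main}

Let $X$ be a closed, oriented, smooth $4$-manifold. A Riemannian metric $g$ splits every $2$-form as $\varphi=\varphi^++\varphi^-$ with $\star\varphi^\pm=\pm\varphi^\pm$. The summands are the self-dual (SD) and anti-self-dual (ASD) parts of $\varphi$, and they are harmonic whenever $\varphi$ is. Identifying each cohomology class with its harmonic representative, we get
\[
H^2(X;\R)=\cH^+_g\oplus\cH^-_g,\qquad x=x^++x^- .
\]
This splitting is orthogonal for the cup product $x\cdot y$, which is positive definite on the first summand and negative definite on the second. Their dimensions are $b_2^+$ and $b_2^-$. Our aim is a short proof of the following statement.

\begin{theorem}\label{t:main}
Let $E_1,\dots,E_n\subset X$ be disjoint embedded $(-1)$-spheres, with Poincar\'e dual classes $e_1,\dots,e_n$. Then $X$ carries a Riemannian metric $g$ for which $e_1,\dots,e_n\in\cH_g^-$. Equivalently,
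\[
\int_{E_i}u=0\qquad\text{for all $i$ and all SD harmonic forms $u$.}
\]
\end{theorem}

For $b_2^+\le3$ this is the main theorem of Shevchishin and Smirnov \cite{SS1}. Their proof starts from Taubes's construction of an SD harmonic form with a circle of zeros. It then glues harmonic forms across a long neck, computes the leading term of their periods, and establishes transversality by means of a Green's function. The sequel \cite{SS2} adapts this scheme to $(-2)$-spheres, again for $b_2^+\le3$. None of these steps is needed below. We use the Hodge theorem, Brouwer's fixed point theorem, and textbook facts about surfaces and $2$-forms in four dimensions. Since Theorem~\ref{t:main} can be proved one component at a time, \emph{we assume from now on that $X$ is connected}.

\begin{remark}
For $n=1$ there is another route. After the orientation of $X$ is reversed, $e_1$ is the class of a near-symplectic form by Gay and Kirby \cite{GK}, and such a form is SD for some metric \cite[Proposition~1]{ADK}. This treats only one class at a time.
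\end{remark}

Theorem~\ref{t:main} is a statement about the image of the \emph{period map} $P(g)=\cH^+_g$, which takes values in the set $\Omega$ of maximal positive definite subspaces of $H^2(X;\R)$. Katz conjectured that $P$ is onto; see \cite{Katz} and the introduction to \cite{Scad}. Scaduto \cite{Scad} proved that its image is dense, and that it is onto if $b_2^+=1$ or $b_2^-=1$. Density does not give Theorem~\ref{t:main}, which imposes a closed condition of codimension $nb_2^+$ on $P(g)$. The main estimate in our proof is uniform in the cohomology classes, and so a little linear algebra gives the general case as well.

\begin{theorem}\label{t:onto}
For every $H\in\Omega$ there is a Riemannian metric $g$ on $X$ with $\cH^+_g=H$.
\end{theorem}

Two ideas are taken from the papers above. The plan of solving the problem approximately with a degenerating metric, and then correcting the metric within a finite-dimensional family, comes from \cite{SS1}. Representing orthogonal classes by surfaces and separating these by tubing is the starting point of \cite{Scad}. The new step is to make the Thom forms of two surfaces overlap at a shared double point, where the correction can be written down explicitly.

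\section{Sketch proof of Theorem \ref{t:main}}\label{sketch}

Put $b=b_2^+$. Choose integral classes $a_1,\dots,a_b$ of positive square, orthogonal to one another and to the $e_i$. It is enough to find a metric for which the harmonic representatives of $a_j$ and $e_i$ are $L^2$-orthogonal for all $i,j$. This is a system of $nb$ equations.

In \S\,\ref{forms} we represent multiples of $a_j$ and $e_i$ by closed forms $\psi_j$ and $\tau_i$ whose wedge products have, at each point, the signs that the cup products suggest: $\psi_j\wedge\psi_j\ge0$, $\tau_i\wedge\tau_i\le0$, and all mixed products are zero. Moreover, each pair $(i,j)$ has its own coordinate chart, in which
\begin{equation}\label{model}
\psi_j=dx_1\wedge dx_2+dx_3\wedge dx_4,\qquad
\tau_i=dx_1\wedge dx_2-dx_3\wedge dx_4,
\end{equation}
and the other forms vanish. In \S\,\ref{polar}, pointwise linear algebra produces a metric for which the $\psi_j$ are nearly SD and the $\tau_i$ are nearly ASD. It is Euclidean on a fixed part of each chart.

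A closed form that is nearly SD or nearly ASD is $L^2$-close to its harmonic part, with a constant independent of the metric. We can therefore compute with $\psi_j$ and $\tau_i$ in place of the harmonic forms. Rescaling the $(x_3,x_4)$-directions in the chart of the pair $(i,j)$ changes the inner product of $\psi_j$ with $\tau_i$ to first order, and leaves the other $nb-1$ inner products alone. In \S\,\ref{main_proof} we deduce from Brouwer's theorem that some choice of these $nb$ rescalings solves the system exactly.

\section{A tubing argument}\label{forms}

Let $b,n,m$ be positive integers. Let $a_1,\dots,a_b,e_1,\dots,e_n\in H^2(X;\Z)$ be any pairwise orthogonal classes such that
\begin{equation}\label{large}
a_j\cdot a_j\ge 2mn,\qquad e_i\cdot e_i\le-2mb .
\end{equation}
Only $m=1$ is needed for Theorem~\ref{t:main}.

\begin{lemma}\label{l:forms}
The classes $a_j$ and $e_i$ are represented by closed $2$-forms $\psi_j$ and $\tau_i$ with the following properties.
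\begin{itemize}
\item[(a)] Everywhere on $X$ we have $\psi_j\wedge\psi_j\ge0$ and $\tau_i\wedge\tau_i\le0$, and the wedge product of any two different members of the list $\psi_1,\dots,\psi_b,\tau_1,\dots,\tau_n$ is zero.
\item[(b)] For each pair $(i,j)$ there are $m$ oriented charts with range $(0,1)^4$, said to be of type $(i,j)$, in which \eqref{model} holds and the other forms of the list vanish. The domains of these $mnb$ charts are disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: surfaces.} Choose disjoint closed balls in $X$, with $m$ of them assigned to each pair $(i,j)$. Identify each one, preserving orientation, with the ball of radius $10$ in $\C^2$, with coordinates $(z,w)$. Let $W$ be the complement of their interiors. We construct closed, oriented, immersed surfaces $\Sigma_j$ and $S_i$, dual to $a_j$ and $e_i$, such that:
\begin{itemize}
\item their parts in $W$ are connected, embedded and pairwise disjoint;
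\item a ball assigned to $(i,j)$ meets only $\Sigma_j$ and $S_i$, and in it
\[
\Sigma_j=\{z=0\}\cup\{w=0\},\qquad S_i=\{z=1\}\cup\{w=1\}.
\]
The first three discs have the complex orientation, and $\{w=1\}$ has the opposite one.
\end{itemize}
Thus each ball contains a positive double point of $\Sigma_j$, a negative double point of $S_i$, and two points of $\Sigma_j\cap S_i$ of opposite signs.

Every class in $H^2(X;\Z)$ is dual to an embedded oriented surface \cite[\S\,1.2]{GS}, which can be moved off the balls. Start with such surfaces and add the prescribed discs, each closed up to a null-homologous sphere by a disc just outside its ball. All further changes take place in the interior of $W$ and preserve homology classes. Put the surfaces in general position. Remove the double points of each surface in $W$ by replacing two crossing discs with an annulus. Then make the part of each surface in $W$ connected by adding thin tubes along arcs that otherwise miss all the surfaces.

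Any two of the surfaces, $S$ and $S'$, have algebraic intersection number zero in $W$, because their classes are orthogonal and each ball contributes zero. If they meet in $W$, join two intersection points of opposite signs by an arc in $S\cap W$ that avoids all other intersection points. Replace the two small discs of $S'$ at its ends by the normal circle bundle of $S$ over the arc. This removes two intersection points, creates none, and keeps $S'\cap W$ connected, oriented and embedded. Repeating the move gives the required surfaces.

\smallskip
\emph{Step 2: Thom forms.} Fix an auxiliary metric that is Euclidean on the balls. Let $S$ be one of the surfaces and $\nu$ its normal bundle. The Euler number of $\nu$ is $[S]\cdot[S]$ minus twice the signed number of double points. By \eqref{large}, it is $\ge0$ for $\Sigma_j$ and $\le0$ for $S_i$. Hence the Euler class is represented by a $2$-form $\kappa$ on $S$ that vanishes near the flat discs, with $\kappa\ge0$ for $\Sigma_j$ and $\kappa\le0$ for $S_i$.

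Take a metric connection on $\nu$ that is the product connection over the flat discs and is flat near them. Its Euler form differs from $\kappa$ by the differential of a $1$-form compactly supported in the complement of the discs, since that complement is connected. After correcting the connection by this $1$-form, we may assume that its Euler form is $\kappa$. The associated angular form $\theta$, defined off the zero section and of integral $1$ on each fibre circle, then satisfies $d\theta=-\kappa$.

Let $r$ be the fibre radius and let $0<r_0<1$ be small. Choose a smooth function $f(r)$ that equals $-1$ for $r\le r_0/2$, equals $0$ for $r\ge r_0$, and has $f'>0$ in between. The form
\[
\Phi=d(f\theta)=df\wedge\theta-f\kappa
\]
extends smoothly over the zero section and represents the Thom class of $\nu$ \cite[\S\,6]{BT}. Its square $\Phi\wedge\Phi=-2ff'\,dr\wedge\theta\wedge\kappa$ is $\ge0$ for $\Sigma_j$ and $\le0$ for $S_i$.

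For small $r_0$, the normal exponential maps immerse the $r_0$-disc bundles in $X$, and overlaps occur only near the four crossing points in each ball. Push the forms $\Phi$ forward, adding the two sheets near each double point. We obtain closed forms $\psi_j$ and $\tau_i'$ representing $a_j$ and $e_i$. In each ball write $D_R=\{|z|<R,\ |w|<R\}$. Outside the polydiscs $D_2$ there are no overlaps, so these forms satisfy (a) there. On the polydisc $D_4$ of a ball assigned to $(i,j)$, the only non-zero forms are
\[
\psi_j=\beta(z)+\beta(w),\qquad \tau_i'=\beta(z-1)-\beta(w-1),
\]
where $\beta(z)=\frac1{2\pi}\,df(|z|)\wedge d\arg z$.

\smallskip
\emph{Step 3: merging the double points.} The forms $\beta(z)$ and $\beta(z-1)$ on $\C$ have the same integral and have compact support in $\{|z|<2\}$. So $\beta(z)-\beta(z-1)=d\lambda(z)$ for a $1$-form $\lambda$ with compact support in that disc. Let $\chi$ be a smooth function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Define
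\[
\tau_i=\tau_i'+d\bigl(\chi(|w|)\,\lambda(z)-\chi(|z|)\,\lambda(w)\bigr)
\]
in every ball assigned to a pair $(i,j)$, and $\tau_i=\tau_i'$ elsewhere. The $1$-form in parentheses has compact support in $D_4$. Thus $\tau_i$ represents $e_i$, and it remains to check (a) on $D_4$.

Near a point of $D_4$ with $|w|\ge2$ we have $\psi_j=\beta(z)$ and $\tau_i=\beta(z-1)+d(\chi(|w|)\lambda(z))$. Both forms are pulled back from $\R^3$ by the map $(z,|w|)$, so their squares and their product vanish. The same reasoning applies where $|z|\ge2$. Finally, on $D_2$,
\[
\psi_j=\beta(z)+\beta(w),\qquad\tau_i=\beta(z)-\beta(w).
\]
Here $\psi_j\wedge\tau_i=0$ and $\psi_j\wedge\psi_j=-\tau_i\wedge\tau_i=2\beta(z)\wedge\beta(w)\ge0$. This proves (a). For (b), use the coordinates
\[
x_1=1+f(|z|),\quad x_2=\frac{\arg z}{2\pi},\quad x_3=1+f(|w|),\quad x_4=\frac{\arg w}{2\pi}
\]
on the part of $D_2$ where $|z|,|w|\in(r_0/2,r_0)$ and $\arg z,\arg w\in(0,2\pi)$.
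\end{proof}

\section{Polar decomposition}\label{polar}

We recall that every smooth rank $3$ subbundle of $\Lambda^2T^*X$ on which the wedge product is positive definite is the bundle of SD forms of a unique conformal structure, and that its wedge-orthogonal complement is then the bundle of ASD forms \cite[\S\,1.1]{DK}. We obtain such subbundles by imitating the usual construction of an almost complex structure compatible with a symplectic form \cite[\S\,2.5]{MS}.

\begin{lemma}\label{l:metric}
Let $\psi_j,\tau_i$ be $2$-forms with property \textup{(a)}, and let $g_0$ be a metric on $X$. There are metrics $g_\delta$, $\delta>0$, such that
\[
\|\psi_j^-\|\to0\quad\text{and}\quad\|\tau_i^+\|\to0\qquad\text{as }\delta\to0,
\]
where the splitting and the $L^2$-norm are those of $g_\delta$. Moreover, $g_\delta=g_0$ at every point at which all $\psi_j$ are SD and all $\tau_i$ are ASD for $g_0$.
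\end{lemma}

\begin{proof}
Define a symmetric form $q$ of signature $(3,3)$ on $\Lambda^2=\Lambda^2T^*X$ by $u\wedge v=q(u,v)\,\mathrm{vol}_{g_0}$. Write $\varphi_1,\dots,\varphi_{b+n}$ for the given forms, and consider the endomorphism
\[
L_\delta u=\delta\star_0u+\sum_kq(\varphi_k,u)\,\varphi_k
\]
of $\Lambda^2$. For $\delta>0$ the form
\[
q(L_\delta u,v)=\delta\,\langle u,v\rangle_{g_0}+\sum_kq(\varphi_k,u)\,q(\varphi_k,v)
\]
is an inner product on each fibre. Take a basis that is orthonormal for it and orthogonal for $q$. Each basis vector $u$ is an eigenvector of $L_\delta$ with eigenvalue $1/q(u,u)$. Hence $\Lambda^2$ is the $q$-orthogonal sum of the positive and negative spectral subspaces of $L_\delta$, and $q$ is positive definite on the first and negative definite on the second. These subspaces vary smoothly over $X$, because the eigenvalues are real and never zero. Let $g_\delta$ be the metric that has them as its SD and ASD bundles and has the same volume form as $g_0$.

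At a point where the $\psi_j$ are SD and the $\tau_i$ are ASD for $g_0$, the operator $L_\delta$ preserves the SD and ASD subspaces of $g_0$. Since $q(L_\delta u,u)>0$ for $u\neq0$, its eigenvalues are positive on the former and negative on the latter. So $g_\delta=g_0$ there.

Let $N(L)$ denote the sum of the absolute values of the eigenvalues of $L$, counted with algebraic multiplicity. It is a continuous function of $L$. The Hodge star $\star_\delta$ of $g_\delta$ is the sign of $L_\delta$, so
\[
N(L_\delta)=\tr(\star_\delta L_\delta)=\delta\tr(\star_\delta\star_0)+\sum_k|\varphi_k|^2_{g_\delta}\ \ge\ \sum_k|\varphi_k|^2_{g_\delta}.
\]
The inequality holds because $\tr(\star_\delta\star_0)=\sum_l|{\star_0}\omega_l|^2_{g_\delta}$ for any $g_0$-orthonormal basis $\omega_l$ of $\Lambda^2$.

On the other hand, $L_0$ is a composite $\Lambda^2\to\R^{b+n}\to\Lambda^2$. The composite in the other order is the matrix $\bigl(q(\varphi_k,\varphi_l)\bigr)$, which is diagonal by (a). The two composites have the same non-zero eigenvalues, with multiplicities, so $N(L_0)=\sum_k|q(\varphi_k,\varphi_k)|$. Using the signs in (a), we conclude that
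\[
2\sum_j|\psi_j^-|_{g_\delta}^2+2\sum_i|\tau_i^+|_{g_\delta}^2
=\sum_k\Bigl(|\varphi_k|^2_{g_\delta}-|q(\varphi_k,\varphi_k)|\Bigr)
\le N(L_\delta)-N(L_0).
\]
The right-hand side tends to zero uniformly on the compact manifold $X$. As the volume form does not depend on $\delta$, integration completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{main_proof}

Write $(\varphi,\varphi')_g=\int_X\varphi\wedge\star\varphi'$ for the $L^2$ inner product of $2$-forms. For cohomology classes $x,y$, let $(x,y)_g$ be the inner product of their harmonic representatives, so that
\begin{equation}\label{hodge-product}
(x,y)_g=x\cdot y^+-x\cdot y^- .
\end{equation}
This depends continuously on $g$. Indeed, $(x,x)_g$ is the minimum of $\|\varphi\|^2_g$ over the closed forms representing $x$, and the ratio of the $L^2$-norms of two $C^0$-close metrics is uniformly close to $1$.

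For any metric $g$ and any closed $2$-forms $\psi$ and $\tau$, we have
\begin{equation}\label{hodge}
\bigl|([\psi],[\tau])_g-(\psi,\tau)_g\bigr|\le\|\psi^-\|^2+\|\tau^+\|^2 .
\end{equation}
To see this, write $\psi=h+d\xi$ and $\tau=h'+d\xi'$ with $h,h'$ harmonic. By Stokes' theorem $\int_Xd\xi\wedge d\xi=0$, so $\|d\xi\|^2=2\|(d\xi)^-\|^2$. The harmonic form $h^-$ is orthogonal to $d\xi$, and hence to $(d\xi)^-$. Therefore $\|d\xi\|^2\le2\|\psi^-\|^2$, and in the same way $\|d\xi'\|^2\le2\|\tau^+\|^2$. The left-hand side of \eqref{hodge} equals $|(d\xi,d\xi')_g|$, which is at most $\frac12(\|d\xi\|^2+\|d\xi'\|^2)$.

For $s=(s_{ij})\in\R^{nb}$ we put $|s|=\max|s_{ij}|$.

\begin{lemma}\label{l:solve}
There is a constant $c>0$, depending only on $b$ and $n$, with the following property. If $a_1,\dots,a_b,e_1,\dots,e_n$ are pairwise orthogonal integral classes satisfying \eqref{large}, and $t\in\R^{nb}$ has $|t|\le c$, then there is a metric $g$ on $X$ such that
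\[
(a_j,e_i)_g=m\,t_{ij}\qquad\text{for all }i,j.
\]
\end{lemma}

\begin{proof}
Fix once and for all a smooth function $\rho$ with compact support in $(0,1)^4$ and $\int\rho\,dx=\frac12$. Take the forms and charts of Lemma~\ref{l:forms}. Choose a metric $g_0$ that is Euclidean on the support of $\rho$ in each chart, and let $g_\delta$ be given by Lemma~\ref{l:metric}. By (b), $g_\delta$ is also Euclidean on these sets. For $|s|\le1$ define
\[
g_{\delta,s}=g_\delta+(e^{s_{ij}\rho}-1)(dx_3^2+dx_4^2)\quad\text{in each chart of type }(i,j),
\]
and $g_{\delta,s}=g_\delta$ elsewhere.

Consider the support of $\rho$ in a chart of type $(i,j)$, and put $\sigma=s_{ij}\rho$. There the Hodge star of $g_{\delta,s}$ sends $dx_1\wedge dx_2$ to $e^{\sigma}dx_3\wedge dx_4$, and $dx_3\wedge dx_4$ to $e^{-\sigma}dx_1\wedge dx_2$. So \eqref{model} gives
\[
\psi_j\wedge\star\tau_i=2\sinh\sigma\,dx,\qquad
|\psi_j^-|^2\,\mathrm{vol}=|\tau_i^+|^2\,\mathrm{vol}=(\cosh\sigma-1)\,dx .
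\]
The other forms vanish in this chart. Summing over the charts, we find
\begin{align*}
(\psi_j,\tau_i)_{g_{\delta,s}}&=(\psi_j,\tau_i)_{g_\delta}+2m\int\sinh(s_{ij}\rho)\,dx,\\
\|\psi_j^-\|^2_{g_{\delta,s}}&=\|\psi_j^-\|^2_{g_\delta}+m\sum_{k=1}^n\int\bigl(\cosh(s_{kj}\rho)-1\bigr)\,dx,\\
\|\tau_i^+\|^2_{g_{\delta,s}}&=\|\tau_i^+\|^2_{g_\delta}+m\sum_{l=1}^b\int\bigl(\cosh(s_{il}\rho)-1\bigr)\,dx.
\end{align*}
In each line, the first term on the right is independent of $s$ and tends to zero with $\delta$. For the last two lines this is Lemma~\ref{l:metric}. For the first line, note that in the metric $g_\delta$
\[
|(\psi_j,\tau_i)|\le\|\psi_j^+\|\,\|\tau_i^+\|+\|\psi_j^-\|\,\|\tau_i^-\|,
\]
while $\|\psi_j^+\|^2=a_j\cdot a_j+\|\psi_j^-\|^2$ and $\|\tau_i^-\|^2=-e_i\cdot e_i+\|\tau_i^+\|^2$ stay bounded.

Define a continuous map $F$ by $F_{ij}(s)=\frac1m(a_j,e_i)_{g_{\delta,s}}$. We apply \eqref{hodge} and Taylor's formula to the three identities, recalling that $2\int\rho\,dx=1$. The result is
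\begin{equation}\label{near-id}
|F(s)-s|\le C|s|^2+\varepsilon(\delta)\qquad\text{for }|s|\le1,
\end{equation}
where $C\ge1$ depends only on $b$ and $n$, and $\varepsilon(\delta)\to0$ as $\delta\to0$.

Put $R=1/(3C)$ and $c=R/3$, and fix $\delta$ with $\varepsilon(\delta)\le R/3$. If $|t|\le c$, then by \eqref{near-id} the map $s\mapsto s-F(s)+t$ sends the cube $|s|\le R$ into itself. By Brouwer's theorem it has a fixed point $s$. Then $F(s)=t$, and we take $g=g_{\delta,s}$.
\end{proof}

Now let $e_1,\dots,e_n$ be the classes of Theorem~\ref{t:main}, and put $b=b_2^+$. There is nothing to prove if $b=0$ or $n=0$. The $e_i$ are pairwise orthogonal and have negative squares. By diagonalizing the cup product over $\mathbb{Q}$ on their orthogonal complement, we find pairwise orthogonal integral classes $a_1,\dots,a_b$ of positive square in that complement. After multiplication by a large integer, the classes $a_j,e_i$ satisfy \eqref{large} with $m=1$. Lemma~\ref{l:solve} with $t=0$ therefore gives a metric $g$ with $(a_j,e_i)_g=0$ for all $i,j$. By \eqref{hodge-product},
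\[
2\,a_j\cdot e_i^+=a_j\cdot e_i+(a_j,e_i)_g=0 .
\]
Thus $e_i^+$ is orthogonal to the maximal positive definite subspace spanned by the $a_j$. It follows that $\|e_i^+\|^2=e_i^+\cdot e_i^+\le0$, so $e_i\in\cH_g^-$. In particular, $\int_{E_i}u=[u]\cdot e_i=0$ for every SD harmonic form $u$. \qed

\section{Proof of Theorem \ref{t:onto}}\label{onto}

Put $b=b_2^+$ and $n=b_2^-$. We may assume that both are positive, since otherwise $\Omega$ is a point. For $H\in\Omega$, let $J_H$ be the involution of $H^2(X;\R)$ equal to $1$ on $H$ and to $-1$ on $H^\perp$. Then $(x,y)_H=x\cdot J_Hy$ is an inner product, and $(x,y)_{P(g)}=(x,y)_g$ by \eqref{hodge-product}.

Choose cup-orthogonal bases $a_j$ of $H$ and $e_i$ of $H^\perp$ so that
\begin{equation}\label{open}
a_j\cdot a_j>2n,\qquad e_i\cdot e_i<-2b,\qquad |(a_j,e_i)_H|<c,
\end{equation}
where $c$ is the constant of Lemma~\ref{l:solve}. The last condition holds because its left-hand side is zero. Approximate these classes by rational ones and apply the Gram--Schmidt process for the cup product, without normalizing. This gives a nearby \emph{rational} orthogonal basis of $H^2(X;\R)$, again denoted by $a_j,e_i$, which still satisfies \eqref{open}.

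Let $k$ be a positive integer such that all $ka_j$ and $ke_i$ are integral. Apply Lemma~\ref{l:solve} to these multiples, with $m=k^2$ and $t_{ij}=(a_j,e_i)_H$. We obtain a metric $g$ with
\[
(a_j,e_i)_{P(g)}=(a_j,e_i)_H\qquad\text{for all }i,j.
\]

It remains to see that these $nb$ numbers determine a point of $\Omega$. Rescale the basis so that its vectors have square $\pm1$. The matrices of $(\,\cdot\,,\cdot\,)_H$ and of $J_H$ then take the form
\[
\begin{pmatrix}A&T\\T^{\top}&B\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}A&T\\-T^{\top}&-B\end{pmatrix},
\]
with $A$ and $B$ symmetric and positive definite. The identity $J_H^2=1$ gives $A^2=1+TT^{\top}$ and $B^2=1+T^{\top}T$. So $T$ determines $A$ and $B$, and hence $J_H$ and $H$. Since $P(g)$ and $H$ have the same block $T$, we conclude that $P(g)=H$. \qed

\end{document}
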